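\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Q{{\mathbb Q}}
\def\FF{{\cal F}}
\def\NN{{\cal N}}

\title{\Large\bf An $L^{1+2/d}\log L$ criterion for weak disorder\\ of directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine which environments give the directed polymer on $\Z^d$, $d\ge3$, a weak disorder phase. Let the site weights be $1+\beta\omega$, where $\omega\ge-1$ is centered. We prove that weak disorder holds for some $\beta>0$ if and only if $\E[\omega_+^{1+2/d}\log(e+\omega_+)]<\infty$. When this condition fails, the partition function decays exponentially for every $\beta>0$. We also prove that the phase transition is sharp whenever $\omega$ has infinite variance, and for borderline tails we find the exponent of the essential singularity of the free energy at $\beta=0$.

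\medskip
\noindent{\bf Keywords}\ \ Directed polymer, weak disorder, martingale, heavy tails, free energy

\noindent{\bf MR Subject Classification}\ \ 60K37, 60G42, 82B44
\end{abstract}

\section{Introduction}
\subsection{Motivation}

The normalized partition function of a directed polymer is a nonnegative martingale, and the polymer is said to be in weak disorder when its limit is non-degenerate. Imbrie and Spencer \cite{IS} and Bolthausen \cite{Bo} found this phase in dimension $d\ge3$ by a second moment computation. Comets and Yoshida \cite{CY} showed that the polymer is diffusive throughout it. For weights with moments of every order, the phase and its boundary are now well understood (see \cite{J1,J2,JL1,JL2,JL3,JL4,L2}).

Less is known for heavy-tailed weights. Viveros \cite{V} proved that, for weights with a Pareto tail, a weak disorder phase exists exactly when the tail exponent exceeds $1+2/d$. For branching processes and super-diffusions, the corresponding question has a complete answer for all offspring laws, namely the $L\log L$ condition of Kesten and Stigum. To our knowledge, no necessary and sufficient condition was known for polymers.

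Here we give such a condition. Our starting point is the method used by Liu, Ren and Song \cite{LRS} to prove a strong law for super-diffusions under an $L\log L$ condition. They write the process as a stochastic integral of the mean semigroup against the compensated jumps. They then cut the jumps at the size of the mean population, and use second moments only for the small ones. Truncations of this kind go back to Asmussen and Hering \cite{AH}.

We write $x_+=\max(x,0)$ and $\E[X;A]=\E[XI_A]$. The letters $c,C$ denote positive finite constants that may change from line to line. The notation $f\asymp g$ means $cg\le f\le Cg$.

\subsection{Model}

Fix $d\ge3$ and put
$$
\alpha=d/2,\qquad \theta=2/d,\qquad p_c=1+2/d,\qquad\text{so that}\quad \alpha p_c=1+\alpha .
$$
Let $(S,\Pi)$ be the simple random walk on $\Z^d$ started at $0$; the letter $\Pi$ also denotes its expectation. Let $g_t(x)=\Pi(S_t=x)$. By the local central limit theorem there are $\kappa\ge1$ and $c_0\in(0,1/2)$ such that, for all $t\ge1$,
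\begin{equation}\label{heat}
\max_x g_t(x)\le\kappa t^{-\alpha},\qquad \#\{x: g_t(x)\ge c_0t^{-\alpha}\}\ge c_0t^{\alpha}.
\end{equation}

Under $\P$, let $\zeta(t,x)$, $t\ge1$, $x\in\Z^d$, be independent copies of a random variable $\zeta\ge0$ with $\E\zeta=1$. Let $\FF_n$ be generated by the environment up to time $n$. Let $\sigma_{s,y}$ be the shift $\zeta(t,x)\mapsto\zeta(s+t,y+x)$. Define
$$
V_t(x)=\Pi\Big[\prod_{s=1}^{t-1}\zeta(s,S_s);\,S_t=x\Big],\qquad W_t(x)=\zeta(t,x)V_t(x),\qquad W_t=\sum_xW_t(x),
$$
with $W_0(x)=I_{\{x=0\}}$. Then $(W_n)$ is a nonnegative martingale of mean one. Denote its limit by $W_\infty$. We say that
\begin{itemize}
\item \emph{weak disorder} holds if $\P(W_\infty>0)>0$;
\item \emph{very strong disorder} holds if $\E\sqrt{W_n}\le Ce^{-cn}$ for all $n$.
\end{itemize}
In the second case $W_n\to0$ exponentially fast almost surely.

As in \cite{V}, a temperature is introduced by taking
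\begin{equation}\label{family}
\zeta=1+\beta\omega,\qquad 0\le\beta\le1,\qquad\text{where }\ \omega\ge-1,\quad \E\omega=0 .
\end{equation}
Every law of $\zeta$ occurs in this way. For $\beta<1$ the weights are positive, so the free energy
$$
f(\beta)=\limsup_{n\to\infty}\frac1n\log W_n\le 0
$$
is almost surely constant by Kolmogorov's zero-one law.

\subsection{Stochastic Integral Representation and Main Results}

Suppose that $\zeta=\zeta^o+\xi$, where $\zeta^o$ is another environment, and mark its partition functions with a superscript $o$. Along any path,
$$
\prod_{s\le n}\zeta_s-\prod_{s\le n}\zeta^o_s=\sum_{s\le n}\Big(\prod_{r<s}\zeta_r\Big)\,\xi_s\prod_{s<r\le n}\zeta_r^o .
$$
The Markov property of $S$ therefore gives
\begin{align}
W_n&=W_n^o+\sum_{s=1}^{n}\sum_y V_s(y)\,\xi(s,y)\,\big(W^o_{n-s}\circ\sigma_{s,y}\big),\label{rep1}\\
V_t(x)&=V^o_t(x)+\sum_{s=1}^{t-1}\sum_y V_s(y)\,\xi(s,y)\,\big(V^o_{t-s}(x-y)\circ\sigma_{s,y}\big).\label{rep2}
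\end{align}
For $\zeta^o\equiv1$ this is the discrete form of the representation in \cite{LRS}.

The mean mass of the site $(t,x)$ is $g_t(x)$. Following \cite{LRS}, we regard the jump there as large when $\zeta(t,x)g_t(x)\ge1$. The compensator of the large jumps, $\sum_{t,x}g_t(x)\E[\zeta;\zeta g_t(x)\ge1]$, is finite when $\E\zeta^{p_c}<\infty$. This suggests an answer, and the suggestion agrees with the known result, which we recall for comparison only.

\begin{thm}[{\cite{V}}]\label{known}
In \eqref{family}, suppose that $\P(\omega\ge u)\sim Cu^{-\gamma}$ with $\gamma\in(1,2)$. Then weak disorder holds for some $\beta>0$ if and only if $\gamma>p_c$.
\end{thm}

The suggested answer is wrong. A large jump restarts the polymer from a single site, so large jumps can form chains. The weight of these chains is governed by $\sum_{t,x}\E[(\zeta g_t(x))^{p_c};\zeta g_t(x)\ge1]$, which carries an extra logarithm. Our main result is the following.

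\begin{thm}\label{main}
For the family \eqref{family}, the following are equivalent:
\begin{description}
\item{(1)} $\E\big[\omega_+^{1+2/d}\log(e+\omega_+)\big]<\infty$;
\item{(2)} weak disorder holds for some $\beta\in(0,1]$;
\item{(3)} $\sup_n\E W_n^{1+2/d}<\infty$ for all small $\beta$.
\end{description}
If they fail, very strong disorder holds for every $\beta\in(0,1]$.
\end{thm}

The next theorem describes the whole phase diagram when the variance is infinite.

\begin{thm}\label{sharp}
Suppose that $\E\zeta^2=\infty$. If
\begin{equation}\label{crit}
\sum_x\E\,W_t(x)^{1+2/d}\le1\qquad\text{for all }t\ge1,
\end{equation}
then $\sup_n\E W_n^p<\infty$ for every $p\in(1,p_c)$, and weak disorder holds. Otherwise very strong disorder holds.
\end{thm}

\begin{corollary}\label{cor}
In \eqref{family}, suppose that $\E\omega^2=\infty$. There is $\beta_c\in[0,1]$ such that weak disorder holds for $\beta\le\beta_c$ and very strong disorder holds for $\beta>\beta_c$. Moreover, $\beta_c>0$ if and only if condition (1) of Theorem \ref{main} holds.
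\end{corollary}

Finally, we measure the strength of the disorder when condition (1) barely fails.

\begin{thm}\label{free}
In \eqref{family}, suppose that $\P(\omega>u)\asymp u^{-p_c}(\log u)^{-a}$ for large $u$, where $a\le2$. Then, for small $\beta>0$,
\begin{align*}
c\,\beta^{-p_c/(2-a)}\le\log\frac1{|f(\beta)|}&\le C\beta^{-p_c/(2-a)}\log\frac1\beta&&\text{if }a<2,\\
c\,\beta^{-p_c}\le\log\log\frac1{|f(\beta)|}&\le C\beta^{-p_c}&&\text{if }a=2.
\end{align*}
\end{thm}

\begin{remark}
(i) Theorem \ref{main} contains Theorem \ref{known} and needs no regularity of the tail. The laws in Theorem \ref{free} with $1<a\le2$ satisfy $\E\omega_+^{1+2/d}<\infty$, yet have no weak disorder phase. The case $a=0$ includes the marginal Pareto case of \cite{V}, for which we obtain $|f(\beta)|=\exp(-\beta^{-(d+2)/(2d)+o(1)})$.

(ii) For weights with moments of every order, sharpness of the transition is due to Junk and Lacoin \cite{JL1,JL2}. Theorem \ref{sharp} covers a class disjoint from theirs.

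(iii) We do not prove sharpness for heavy-tailed weights of finite variance, and we have not removed the factor $\log(1/\beta)$ from Theorem \ref{free}. Neither limitation affects Theorem \ref{main}.
\end{remark}

\begin{remark}
Besides \cite{LRS}, we rely on the following ideas.

(i) Lemma \ref{step} is close to the way Lacoin \cite{L2} controls additional noise through point-to-point moments; see also \cite{J2}. We iterate it over doubly exponential ranges of jump sizes, with exponents decreasing to $p_c$. This is modelled on Yano's extrapolation theorem \cite{Y}.

(ii) The size-biased description of the environment is due to Birkner \cite{Bi}. Lemma \ref{coarse} is the coarse-graining argument of \cite{L1}, in a form like that of \cite{BCT}. Testing for rare local peaks, and amplifying peaks as in Section 3, are ideas of Junk \cite{J1} and of Junk and Lacoin \cite{JL1,JL3}.

(iii) We were led to the logarithm, and to the exponents in Theorem \ref{free}, by the analogous results for the Derrida--Retaux recursion \cite{CEGM,DR,HS}. A logarithm of the same form appears, for small jumps, in a sufficient condition for solving the heat equation with L\'evy noise \cite{BCL}. No result of these papers is used.
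\end{remark}

\section{Proof of Theorem \ref{main}}

We deduce Theorem \ref{main} from a quantitative statement. Put
$$
\NN(\zeta)=\E\big[(\zeta-1)^2;\zeta\le e\big]+\E\big[\zeta^{p_c}\log\zeta;\zeta>e\big]\in[0,\infty].
$$

\begin{thm}\label{quant}
There are constants $0<c_d<C_d<\infty$, depending only on $d$, such that:
\begin{description}
\item{(1)} if $\NN(\zeta)\le c_d$, then $\sup_n\E W_n^{p_c}\le2$;
\item{(2)} if $\NN(\zeta)\ge C_d$, then very strong disorder holds.
\end{description}
\end{thm}

For part (1) we cut the weights into shells. Let
$$
A_0=\{\zeta\le e\},\qquad A_j=\{\exp(2^{j-1})<\zeta\le\exp(2^j)\}\quad(j\ge1),\qquad X_j=\zeta I_{A_j}.
$$
Let $X_0',X_1',\dots$ be independent, with $X_j'$ distributed as $X_j$. Put $\zeta'=\sum_jX_j'$, and let $W_n'$ be the partition function with independent weights distributed as $\zeta'$.

\begin{lemma}\label{dom}
For all $n$ and $p\ge1$, $\E W_n^p\le\E(W_n')^p$.
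\end{lemma}

\begin{proof}
Let $\varphi$ be convex and nondecreasing on $[0,\infty)$. For $x_j\ge0$ with finite sum,
$$
\varphi\Big(\sum_jx_j\Big)-\varphi(0)\ge\sum_j\big(\varphi(x_j)-\varphi(0)\big),
$$
with equality if at most one $x_j$ is nonzero. Taking expectations gives $\E\varphi(\zeta')\ge\E\varphi(\zeta)$. Now $W_n^p$ depends on finitely many weights and is convex and nondecreasing in each. Replace them one at a time.
\end{proof}

Write $a_t(p)=\sum_x\E V_t(x)^p$. Since $\sum_x\E V_t(x)=1$, this is the moment of order $p-1$ of $V_t(x)$ under the probability measure $V_t(x)\,d\P$ on pairs consisting of an environment and a point $x$. Hence
\begin{equation}\label{mono}
p\mapsto a_t(p)^{1/(p-1)}\ \text{ is nondecreasing on }(1,\infty).
\end{equation}

\begin{lemma}\label{step}
Let $\zeta=\zeta^o+\xi\ge0$, where $\zeta^o\ge0$ and $\xi$ are bounded and independent, and $\E\xi=0$. For $1<p\le2$,
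\begin{align*}
a_t(p)&\le a_t^o(p)+2\,\E|\xi|^p\sum_{s=1}^{t-1}a_s(p)\,a^o_{t-s}(p),\\
\sup_n\E W_n^p&\le\Big(1+2\,\E|\xi|^p\sum_{s\ge1}a_s(p)\Big)\sup_n\E(W_n^o)^p .
\end{align*}
\end{lemma}

\begin{proof}
We use the elementary inequality $|x+y|^p\le|x|^p+p\,{\rm sgn}(x)|x|^{p-1}y+2|y|^p$. It implies the bound of von Bahr and Esseen \cite{BE}: a bounded martingale $(M_i)$ satisfies
$$
\E|M_k|^p\le\E|M_0|^p+2\sum_{i=1}^k\E|M_i-M_{i-1}|^p .
$$
Reveal the whole field $\zeta^o$ first, and then the variables $\xi(s,y)$ one by one in order of nondecreasing $s$. The terms of the double sums in \eqref{rep1} and \eqref{rep2} are martingale differences for this filtration. The three factors in each term depend on times before $s$, equal to $s$, and after $s$, respectively. They are therefore independent. Apply the bound to \eqref{rep1} and \eqref{rep2}, and sum the second result over $x$.
\end{proof}

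\begin{proof}[Proof of Theorem \ref{quant}(1)]
For $j\ge0$ put
$$
\xi_j=X_j'-\E X_j,\qquad p_j=p_c+(1-\theta)2^{-j},\qquad \mu_j=2^j\,\E|\xi_j|^{p_j}.
$$
Since $p_0=2$, we have $\mu_0\le\E(X_0-1)^2\le\NN(\zeta)$. For $j\ge1$, on $A_j$ we have $\zeta^{p_j-p_c}\le e$ and $2^j\le2\log\zeta$. Also $\E|\xi_j|^{p_j}\le4\E X_j^{p_j}$. Thus $\mu_j\le8e\,\E[\zeta^{p_c}\log\zeta;A_j]$, and
\begin{equation}\label{summu}
\sum_{j\ge0}\mu_j\le23\,\NN(\zeta).
\end{equation}

Let $\gamma_j=\alpha(p_j-1)=1+(\alpha-1)2^{-j}\in(1,\alpha]$ and $C_1=2^{\alpha+1}\alpha/(\alpha-1)$. We have $\sum_{s\ge1}s^{-\gamma_j}\le\gamma_j/(\gamma_j-1)$. Splitting the convolution at $t/2$, we get
\begin{equation}\label{conv}
\sum_{s\ge1}s^{-\gamma_j}\le C_12^j,\qquad \sum_{s=1}^{t-1}s^{-\gamma_j}(t-s)^{-\gamma_j}\le C_12^j\,t^{-\gamma_j}.
\end{equation}
Put $u_j=4\kappa C_1\mu_j$. By \eqref{summu} we can choose $c_d$ so that $\NN(\zeta)\le c_d$ implies $2\alpha\sum_ju_j\le\log2$. Then $u_j\le1/2$, and
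$$
D_j:=\kappa\exp\Big(2\alpha\sum_{i\le j}u_i\Big)\le2\kappa,\qquad m_j:=\exp\Big(\sum_{i\le j}u_i\Big)\le2 .
$$

Consider the bounded nonnegative weights
$$
\zeta^{(j)}=1+\sum_{i\le j}\xi_i=\sum_{i\le j}X_i'+\sum_{i>j}\E X_i,\qquad j\ge-1 .
$$
With $p_{-1}=2$, we claim that for all $j\ge-1$,
\begin{equation}\label{claim}
a_t^{(j)}(p_j)\le(D_jt^{-\alpha})^{p_j-1}\quad(t\ge1),\qquad \sup_n\E\big(W_n^{(j)}\big)^{p_j}\le m_j .
\end{equation}
For $j=-1$ the weights equal $1$, and \eqref{claim} follows from \eqref{heat}.

Assume \eqref{claim} for $j-1$, and put $B=D_{j-1}^{p_j-1}\le2\kappa$. By \eqref{mono}, $a_t^{(j-1)}(p_j)\le Bt^{-\gamma_j}$. Apply Lemma \ref{step} with $\zeta^o=\zeta^{(j-1)}$, $\xi=\xi_j$ and $p=p_j$. Let $B'=B/(1-u_j)$. If $a_s^{(j)}(p_j)\le B's^{-\gamma_j}$ for all $s<t$, then by \eqref{conv},
$$
a_t^{(j)}(p_j)\le(B+2C_1\mu_jBB')\,t^{-\gamma_j}\le(B+u_jB')\,t^{-\gamma_j}=B't^{-\gamma_j}.
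$$
So this bound holds for all $t$. Since $\alpha(p_j-1)\ge1$, we have $B'\le Be^{2u_j}\le D_j^{p_j-1}\le2\kappa$. This proves the first half of \eqref{claim}.

By Jensen's inequality and $m_{j-1}\ge1$, we have $\sup_n\E(W_n^{(j-1)})^{p_j}\le m_{j-1}$. The second inequality of Lemma \ref{step} and \eqref{conv} give
$$
\sup_n\E\big(W_n^{(j)}\big)^{p_j}\le(1+4\kappa C_1\mu_j)\,m_{j-1}\le m_j .
$$
This completes the induction.

In particular $\E(W_n^{(j)})^{p_c}\le2$. As $j\to\infty$, $W_n^{(j)}\to W_n'$ almost surely. Fatou's lemma and Lemma \ref{dom} finish the proof.
\end{proof}

We turn to part (2). Attach to each site an independent uniform variable $U(t,x)$ on $[0,1]$, and include these variables in the environment and in $\FF_n$. A \emph{mark} is an event determined by the pair $(\zeta,U)$ at a single site.

Let $\Q_x$ be the following joint law of a path and an environment. The path $S$ is a simple random walk started at $x$. Given $S$, the sites are independent. The pair $(\zeta,U)$ has its original law off the graph of $S$, and has that law biased by $\zeta$ at the sites $(t,S_t)$. Summing over paths gives
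\begin{equation}\label{bias}
\Q_x(A)=\E[W_n\circ\sigma_{0,x};A],\qquad A\in\FF_n .
\end{equation}
Let $s$ be a finite stopping time for the joint filtration of the path and the environment. Then the path $S_{s+\cdot}-S_s$, together with the environment shifted by $\sigma_{s,S_s}$, is independent of the past and has law $\Q_0$.

\begin{lemma}\label{coarse}
There is $\delta=\delta(d)\in(0,1)$ with the following property. Let $\ell\ge1$ be an integer, $n=\ell^2$ and $\Lambda=\{0,\dots,\ell-1\}^d$. Suppose that $A\in\FF_n$ satisfies $\P(A)\le\delta$ and $\Q_x(A^c)\le\delta$ for all $x\in\Lambda$. Then $\E\sqrt{W_m}\le2^{1-m/n}$ for all $m$.
\end{lemma}

\begin{proof}
For a probability measure $\mu$ on $\Lambda$, put $Z=\sum_x\mu(x)\,W_n\circ\sigma_{0,x}$. By the Cauchy--Schwarz inequality and \eqref{bias},
$$
\E\sqrt Z\le\P(A)^{1/2}+\E[Z;A^c]^{1/2}\le2\sqrt\delta .
$$
For $y\in\Z^d$, let $Z(y)$ be the contribution to $Z$ of the paths ending in $\ell y+\Lambda$. Hoeffding's inequality gives $\E Z(y)\le2\exp(-(|y|_\infty-1)_+^2/2)$. Hence
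$$
\sum_y\E\sqrt{Z(y)}\le\sum_y\min\Big\{2\sqrt\delta,\ \sqrt2\,e^{-(|y|_\infty-1)_+^2/4}\Big\}\le\frac12
$$
if $\delta$ is small enough, uniformly in $\ell$ and $\mu$.

Write $W_{kn}=\sum W[y_1,\dots,y_k]$, where $y_i$ records the box $\ell y_i+\Lambda$ containing $S_{in}$. Given $\FF_{(k-1)n}$, the variable $W[y_1,\dots,y_k]$ is $W[y_1,\dots,y_{k-1}]$ times a copy of $Z(y_k-y_{k-1})$, for an $\FF_{(k-1)n}$-measurable $\mu$. By subadditivity of the square root and induction,
$$
\E\sqrt{W_{kn}}\le\sum_{y_1,\dots,y_k}\E\sqrt{W[y_1,\dots,y_k]}\le2^{-k}.
$$
Since $\sqrt{W_m}$ is a supermartingale, the claim follows for all $m$.
\end{proof}

The next lemma builds the event $A$ from a local event that the path meets often but the environment rarely contains.

\begin{lemma}\label{test}
There are $c_1,c_2>0$, depending only on $d$, with the following property. Let $L\ge1$, and let $E\in\FF_L$ satisfy $\P(E)\le\pi$ and $\Q_0(E)\ge r>0$. Let $M'$ be a mark with $\lambda:=\E[\zeta;M']>0$. Put $\Theta=(\lambda^{-1}+L)/r$. If $\P(M')\,\pi\,\Theta^{1+\alpha}\le c_1$, then
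\begin{equation}\label{decay}
\E\sqrt{W_m}\le2\exp(-c_2m/\Theta)\qquad\text{for all }m .
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\ell^2$ be the smallest square that is at least $2\Theta/\delta$, so that $n\le8\Theta/\delta$. Let $R=\sqrt{2/\delta}$. Let $A\in\FF_n$ be the event that some site $(s,y)$, with $1\le s\le n-L$ and $|y|_\infty\le(R+1)\ell$, carries the mark $M'$ and has its shifted environment in $E$. These two requirements are independent. Therefore
$$
\P(A)\le Cn^{1+\alpha}\,\P(M')\,\pi\le\delta
$$
if $c_1$ is small enough.

Now work under $\Q_x$, with $x\in\Lambda$. Wait for the first time $s\ge1$ at which $(s,S_s)$ carries $M'$. Call the attempt a success if the environment shifted by $\sigma_{s,S_s}$ lies in $E$. End the attempt at time $s+L$, and start waiting again.

The cycles are independent and identically distributed. Each has mean length $\lambda^{-1}+L$ and succeeds with probability at least $r$. By Wald's identity, the time $\tau$ at which the first successful cycle ends has mean at most $\Theta$. Thus $\Q_x(\tau>n)\le\delta/2$. By Doob's inequality, $\Q_x(\max_{t\le n}|S_t-x|>R\ell)\le\delta/2$. Outside these two events, $A$ occurs. Lemma \ref{coarse} gives \eqref{decay}.
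\end{proof}

We now take for $E$ the existence of a chain of large jumps.

\begin{lemma}\label{chain}
There are constants $z_*\ge e$ and $\varepsilon_0,C_2>0$, depending only on $d$, with the following property. Let $M\subset\{z_*<\zeta\le z\}$ be a mark such that
\begin{equation}\label{mark}
\E[\zeta^{p_c};M]\le\varepsilon_0,\qquad \E[\zeta^{p_c}\log\zeta;M]\ge C_2 .
\end{equation}
Let $M'$ and $\lambda$ be as in Lemma \ref{test}, let $k\ge1$, and put $T=\lfloor(\kappa z)^\theta\rfloor$ and $J=1+k\log_2z$. If
\begin{equation}\label{kcond}
\P(M')\,(\lambda^{-1}+kT)^{1+\alpha}(4J)^\alpha\,2^{-k\alpha}\le c_1,
\end{equation}
then \eqref{decay} holds with some $\Theta\le4J(\lambda^{-1}+kT)z^{k\theta}$.
\end{lemma}

\begin{proof}
Define a measure on $[1,z]$ by
$$
\nu(B)=\sum_{t\ge1}\sum_x\P\big(M,\ \zeta g_t(x)\in B\big),\qquad\text{and put}\quad G=\int u^{p_c}\,\nu(du).
$$
By \eqref{heat}, only $t\le T$ contribute, so $\nu$ is finite.

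Take $z_*=c_0^{-2}$. For $\zeta>z_*$, the second part of \eqref{heat} gives
$$
\sum_{t,x}g_t(x)^{p_c}I_{\{\zeta g_t(x)\ge1\}}\ge\sum_{t\le(c_0\zeta)^\theta}\frac{c_0^{1+p_c}}t\ge\frac\theta2\,c_0^{1+p_c}\log\zeta .
$$
So we can choose $C_2$ such that \eqref{mark} implies $G\ge8$. Take $\varepsilon_0=\kappa^{-\theta}/2$. Then the compensator of the marked large jumps along any path is at most
\begin{equation}\label{comp}
\sum_{t\ge1}\E\big[\zeta;M,\ \kappa\zeta t^{-\alpha}\ge1\big]\le\kappa^\theta\,\E[\zeta^{p_c};M]\le\frac12 .
\end{equation}

A \emph{chain} is a sequence of sites $(t_i,x_i)$, $0\le i\le k$, with $(t_0,x_0)=(0,0)$ and $t_0<\dots<t_k$, such that for each $i\ge1$ the site $(t_i,x_i)$ carries $M$ and
$$
\zeta(t_i,x_i)\,g_{t_i-t_{i-1}}(x_i-x_{i-1})\ge1 .
$$
The \emph{gain} of the chain is the product of these $k$ numbers. It lies in $[1,z^k]$.

By independence, the $\P$-expected number of chains with gain in $B$ is $\nu_k(B)$, where $\nu_k$ is the $k$-fold multiplicative convolution of $\nu$. We have $\int u^{p_c}\nu_k(du)=G^k$, and at most $J$ dyadic intervals cover $[1,z^k]$. Hence there is $v\in[1,z^k]$ such that $\pi:=\nu_k([v,2v))$ satisfies
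\begin{equation}\label{window}
v^{p_c}\pi\ge\frac{G^k}{4J}.
\end{equation}
Let $E$ be the event that some chain has gain in $[v,2v)$. Then $E\in\FF_{kT}$ and $\P(E)\le\pi$.

Under $\Q_0$, let $\tau_1$ be the first $t\ge1$ at which $(t,S_t)$ carries $M$ and $\zeta(t,S_t)g_t(S_t)\ge1$. Given $S$, the sites are independent. By \eqref{comp}, the conditional probability that no time before $t$ qualifies is at least $1/2$. Thus, for $B\subset[1,z]$,
$$
\Q_0\big(\tau_1=t,\ S_t=x,\ \zeta(t,x)g_t(x)\in B\big)\ge\tfrac12\,g_t(x)\,\E\big[\zeta;M,\ \zeta g_t(x)\in B\big].
$$
Summing over $(t,x)$, the defective law of the first factor of the gain dominates $\frac12u\,\nu(du)$. Restart at $(\tau_1,S_{\tau_1})$ and repeat, $k$ times in all. The strong Markov property gives
$$
\Q_0(E)\ge2^{-k}\int_{[v,2v)}u\,\nu_k(du)\ge2^{-k}v\pi=:r .
$$

Put $\Theta=(\lambda^{-1}+kT)/r$. Since $\alpha p_c=1+\alpha$, we have $\pi(v\pi)^{-1-\alpha}=(v^{p_c}\pi)^{-\alpha}$. By \eqref{window},
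$$
\pi\,\Theta^{1+\alpha}\le(\lambda^{-1}+kT)^{1+\alpha}(4J)^\alpha\,(2^{p_c}/G)^{k\alpha}.
$$
Here $2^{p_c}/G\le1/2$, so \eqref{kcond} allows us to apply Lemma \ref{test}. Finally, \eqref{window} gives $1/r=2^kv^\theta/(v^{p_c}\pi)\le4Jz^{k\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}(2)]
Choose $z_1\ge z_*$ with $\varepsilon_0\log z_1\ge C_2$. Put $C_d=4+z_1^\theta\log z_1+C_2$. Since $\E\zeta=1$, the part of $\NN(\zeta)$ coming from $\{\zeta\le z_1\}$ is at most $3+z_1^\theta\log z_1$. So if $\NN(\zeta)\ge C_d$, there is $z<\infty$ with
$$
\E[\zeta^{p_c}\log\zeta;\ z_1<\zeta\le z]\ge C_2 .
$$
If $\E[\zeta^{p_c};z_1<\zeta\le z]\le\varepsilon_0$, let $M=\{z_1<\zeta\le z\}$. Otherwise let $M=\{z_1<\zeta\le z,\ U\le u\}$, with $u$ chosen so that $\E[\zeta^{p_c};M]=\varepsilon_0$. In that case $\E[\zeta^{p_c}\log\zeta;M]\ge\varepsilon_0\log z_1\ge C_2$.

Thus \eqref{mark} holds in both cases. Let $M'$ be the sure event, so that $\lambda=1$. Then \eqref{kcond} holds for large $k$, and Lemma \ref{chain} gives very strong disorder.
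\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (1) holds, then $\NN(1+\beta\omega)\to0$ as $\beta\to0$ by dominated convergence. Theorem \ref{quant}(1) gives (3). If (3) holds, then $\E W_\infty=1$ for small $\beta$, which gives (2). If (1) fails, then $\NN(1+\beta\omega)=\infty$ for every $\beta\in(0,1]$. By Theorem \ref{quant}(2), very strong disorder holds for all these $\beta$, and (2) fails.
\end{proof}

\section{Proofs of Theorems \ref{sharp} and \ref{free}}

Define
$$
H_L=\max_{t\le L}\max_xW_t(x),\qquad H=\sup_LH_L,\qquad q=\inf_{u>1}\frac{-\log\P(H>u)}{\log u},
$$
and put $b_t(p)=\sum_x\E W_t(x)^p$. By definition, $\P(H>u)\le u^{-q}$ for all $u>0$. Doob's inequality shows that $q\ge1$. We will use repeatedly that
\begin{equation}\label{super}
W_{t+s}(x+y)\ge W_t(x)\,\big(W_s(y)\circ\sigma_{t,x}\big).
\end{equation}

\begin{lemma}\label{amp}
(1) If $1<p<q$, then $b_t(p)\le1$ for all $t$.

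(2) Suppose that $q<\infty$, and let $\eta>0$. For every $v\ge1$ there is an integer $L_v$ with $1\le L_v\le C(1+\log v)$ and $\P(H_{L_v}>v)\ge cv^{-q-\eta}$. The constants do not depend on $v$.

(3) If $p>1$ and $b_t(p)\le1$ for all $t$, then $q\ge p$.
\end{lemma}

\begin{proof}
(1) The Markov property and $(\sum x_i)^p\ge\sum x_i^p$ give $b_{t+s}(p)\ge b_t(p)b_s(p)$. Hence $b_t(p)^k\le(2kt+1)^d\,\E H^p$, and $\E H^p<\infty$. Let $k\to\infty$.

(2) By the definition of $q$, there are $u_0>1$ and $k_0$ with $\P(H_{k_0}>u_0)\ge u_0^{-q-\eta}$. Stop at the first site where $W_t(x)>u_0^{m-1}$, and use \eqref{super}. Induction on $m$ gives
$$
\P(H_{mk_0}>u_0^m)\ge u_0^{-m(q+\eta)}.
$$
Take the least $m\ge1$ with $u_0^m>v$.

(3) We may assume that $q<\infty$. Markov's inequality gives $\P(H_{L_v}>v)\le L_vv^{-p}$. Compare this with (2), and let $v\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{lemma}\label{low}
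If $q<p_c$, then very strong disorder holds.
\end{lemma}

\begin{proof}
Let $E=\{H_{L_v}>v\}$. Then $\P(E)\le\pi:=v^{-q}$. By \eqref{bias}, optional stopping and Lemma \ref{amp}(2),
$$
\Q_0(E)\ge v\,\P(E)\ge r:=cv^{1-q-\eta}.
$$
Let $M'$ be the sure event in Lemma \ref{test}. Then
$$
\pi\,\Theta^{1+\alpha}\le C(1+\log v)^{1+\alpha}\,v^{\alpha(q-p_c)+\eta(1+\alpha)}.
$$
For small $\eta$, this tends to $0$ as $v\to\infty$.
\end{proof}

\begin{lemma}\label{high}
If $1<p<q<2$, then $\sup_n\E W_n^p<\infty$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ with $q+\eta<2$. Let $N(u)$ be the number of sites $(t,x)$, $t\ge0$, with $W_t(x)>u$. For $0<u<h$, put $v=h/u$, $L=L_v$ and $\rho=\P(H_L>v)$.

Divide the sites with $|x|_1\le t$ into at most $L(2L+1)^d$ classes, according to $t$ modulo $L$ and the coordinates of $x$ modulo $2L+1$. List one class as $(t_i,x_i)$, with $t_i$ nondecreasing, and put
$$
B_i=\{W_{t_i}(x_i)>u\},\qquad E_i=\{H_L\circ\sigma_{t_i,x_i}>v\},\qquad F_i=\bigcap_{j<i}(B_j\cap E_j)^c .
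$$
The event $E_i$ depends only on the sites $(s,y)$ with $t_i<s\le t_i+L$ and $|y-x_i|_\infty\le L$. So it is independent of $B_i\cap F_i$. By \eqref{super}, the disjoint events $B_i\cap E_i\cap F_i$ are contained in $\{H>h\}$. Hence
$$
\rho\sum_i\P(B_i\cap F_i)\le\P(H>h).
$$
On $\{H\le h\}$ every $F_i$ occurs. Summing over the classes, we obtain
$$
\E[N(u);H\le h]\le C\Big(1+\log\frac hu\Big)^{d+1}\Big(\frac hu\Big)^{q+\eta}\,\P(H>h).
$$

Let $\Sigma=\sum_{t\ge0}\sum_xW_t(x)^2=\int_0^\infty2uN(u)\,du$. On $\{H\le h\}$ we have $N(u)=0$ for $u\ge h$. Since $q+\eta<2$, integration gives $\E[\Sigma;H\le h]\le Ch^2\,\P(H>h)$. Therefore
$$
\P(\Sigma>h^2)\le C\,\P(H>h)\le Ch^{-q},
$$
and $\E\Sigma^{p/2}<\infty$.

By \eqref{rep1} with $\zeta^o\equiv1$, we have $W_n-1=\sum_{t\le n}\sum_x(W_t(x)-V_t(x))$. Taken site by site in order of time, this is a sum of martingale differences. Since $\sum_xV_t(x)^2\le\sum_xW_{t-1}(x)^2$, the sum of their squares is at most $2\Sigma$. Burkholder's inequality \cite{Bu} gives $\E|W_n-1|^p\le C\,\E\Sigma^{p/2}$.
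\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
As $p\uparrow2$, $b_1(p)=(2d)^{1-p}\E\zeta^p\to\infty$. So $q<2$ by Lemma \ref{amp}(1).

If \eqref{crit} holds, then $q\ge p_c$ by Lemma \ref{amp}(3), and Lemma \ref{high} applies to every $p\in(1,p_c)$.

If \eqref{crit} fails, then by Fatou's lemma $b_t(p)>1$ for some $t$ and some $p\in(1,p_c)$. Lemma \ref{amp}(1) gives $q\le p<p_c$, and Lemma \ref{low} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For convex $\varphi\ge0$, the function $\beta\mapsto\E\varphi(1+\beta\omega)$ is convex and is minimal at $0$. Hence it is nondecreasing. Applying this at one site after another shows that $b_t(p_c)$ is nondecreasing in $\beta$. By Fatou's lemma it is also lower semicontinuous. So the set of $\beta$ satisfying \eqref{crit}, which contains $0$, is a closed interval $[0,\beta_c]$. Now apply Theorems \ref{sharp} and \ref{main}.
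\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Put $h(L)=L^{2-a}$ if $a<2$, and $h(L)=\log L$ if $a=2$. Fix $K>0$. Define $L=L(\beta)$ by $\beta^{p_c}h(L)=K$, and put $z=e^L$. As $\beta\to0$, we have $L\to\infty$ and $b:=\log(1/\beta)=O(\log L)$. For small $\beta$,
$$
\P(\zeta>u)\asymp\beta^{p_c}u^{-p_c}(b+\log u)^{-a},\qquad u\ge2 .
$$
We also have
$$
\int_1^Ly\,(b+y)^{-a}dy\asymp h(L),\qquad L^{1-a}+\int_0^L(b+y)^{-a}dy=o(h(L)).
$$
Integrating by parts, we obtain for small $\beta$
\begin{gather}
\E[\zeta^{p_c}\log\zeta;z_*<\zeta\le z]\ge cK,\qquad \E[(\zeta\wedge z)^{p_c}\log(\zeta\wedge z);\zeta>2]\le CK,\label{e1}\\
\E[\zeta^{p_c};z_*<\zeta\le z]=o(1),\qquad \E(\zeta-z)_+\le z^{-\theta},\qquad w:=z^{p_c}\P(\zeta>z)\in[L^{-3},1].\label{e2}
\end{gather}
The constants $c,C$ in \eqref{e1} do not depend on $K$.

First take $K$ small. Let $\bar m=\E(\zeta\wedge z)\ge1-z^{-\theta}$ and $\bar\zeta=(\zeta\wedge z)/\bar m$. As $\beta\to0$, $\bar\zeta\to1$ pointwise. So \eqref{e1} gives $\NN(\bar\zeta)\le CK+o(1)\le c_d$. By Theorem \ref{quant}(1), the partition function $\bar W_n$ with weights $\bar\zeta$ has a positive limit with positive probability. Since $W_n\ge\bar m^n\bar W_n$, we get $f(\beta)\ge\log\bar m\ge-2z^{-\theta}$. Thus
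\begin{equation}\label{lower}
\log\frac1{|f(\beta)|}\ge\theta L-\log2 .
\end{equation}

Next take $K$ large. By \eqref{e1} and \eqref{e2}, the mark $M=\{z_*<\zeta\le z\}$ satisfies \eqref{mark} for small $\beta$. Let $M'=\{\zeta>z\}$, so that $\P(M')=wz^{-p_c}$ and $\lambda\ge wz^{-\theta}$. Since $T\le\kappa z^\theta$ and $\theta(1+\alpha)=p_c$,
$$
\P(M')\,(\lambda^{-1}+kT)^{1+\alpha}\le(L^3+\kappa k)^{1+\alpha}.
$$
Also $J\le1+2kL$. So \eqref{kcond} holds with $k=\lceil C\log L\rceil$ for a suitable $C$. Lemma \ref{chain} gives \eqref{decay} with $\log\Theta\le CL\log L$. By Markov's inequality and the Borel--Cantelli lemma, $f(\beta)\le-2c_2/\Theta$. Thus
\begin{equation}\label{upper}
\log\frac1{|f(\beta)|}\le CL\log L .
\end{equation}

If $a<2$, then $L=(K\beta^{-p_c})^{1/(2-a)}$. If $a=2$, then $\log L=K\beta^{-p_c}$. Substituting in \eqref{lower} and \eqref{upper}, each with its own value of $K$, proves the theorem.
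\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH} S. Asmussen and H. Hering, Strong limit theorems for general supercritical branching processes with applications to branching diffusions. {\it Z. Wahrsch. Verw. Gebiete} {\bf 36} (1976), 195--212.
\bibitem{BE} B. von Bahr and C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. {\it Ann. Math. Statist.} {\bf 36} (1965), 299--303.
\bibitem{BCT} Q. Berger, F. Caravenna and N. Turchi, Strong disorder for Stochastic Heat Flow and 2D directed polymers. Preprint (2025).
\bibitem{BCL} Q. Berger, C. Chong and H. Lacoin, The stochastic heat equation with multiplicative L\'evy noise: existence, moments, and intermittency. {\it Comm. Math. Phys.} {\bf 402} (2023).
\bibitem{Bi} M. Birkner, A condition for weak disorder for directed polymers in random environment. {\it Electron. Comm. Probab.} {\bf 9} (2004), 22--25.
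\bibitem{Bo} E. Bolthausen, A note on the diffusion of directed polymers in a random environment. {\it Comm. Math. Phys.} {\bf 123} (1989), 529--534.
\bibitem{Bu} D. L. Burkholder, Martingale transforms. {\it Ann. Math. Statist.} {\bf 37} (1966), 1494--1504.
\bibitem{CEGM} P. Collet, J.-P. Eckmann, V. Glaser and A. Martin, Study of the iterations of a mapping associated to a spin glass model. {\it Comm. Math. Phys.} {\bf 94} (1984), 353--370.
\bibitem{CY} F. Comets and N. Yoshida, Directed polymers in random environment are diffusive at weak disorder. {\it Ann. Probab.} {\bf 34} (2006), 1746--1770.
\bibitem{DR} B. Derrida and M. Retaux, The depinning transition in presence of disorder: a toy model. {\it J. Stat. Phys.} {\bf 156} (2014), 268--290.
\bibitem{HS} Y. Hu and Z. Shi, The free energy in the Derrida--Retaux recursive model. {\it J. Stat. Phys.} {\bf 172} (2018), 718--741.
\bibitem{IS} J. Z. Imbrie and T. Spencer, Diffusion of directed polymers in a random environment. {\it J. Stat. Phys.} {\bf 52} (1988), 609--626.
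\bibitem{J1} S. Junk, Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.
\bibitem{J2} S. Junk, Local limit theorem for directed polymers beyond the $L^2$-phase. arXiv:2307.05097.
\bibitem{JL1} S. Junk and H. Lacoin, Strong disorder and very strong disorder are equivalent for directed polymers. Preprint (2024).
\bibitem{JL2} S. Junk and H. Lacoin, Coincidence of critical points for directed polymers for general environments and random walks. Preprint (2025).
\bibitem{JL3} S. Junk and H. Lacoin, The tail distribution of the partition function for directed polymers in the weak disorder phase. {\it Comm. Math. Phys.} (2025).
\bibitem{JL4} S. Junk and H. Lacoin, Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.
\bibitem{L1} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. {\it Comm. Math. Phys.} {\bf 294} (2010), 471--503.
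\bibitem{L2} H. Lacoin, The localization transition for the directed polymer in a random environment is smooth. arXiv:2505.13382.
\bibitem{LRS} R.-L. Liu, Y.-X. Ren and R. Song, Strong law of large number of a class of super-diffusions. arXiv preprint (2011); {\it Acta Appl. Math.} {\bf 123} (2013).
\bibitem{V} R. Viveros, Directed polymer in $\gamma$-stable random environments. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 57} (2021).
\bibitem{Y} S. Yano, Notes on Fourier analysis (XXIX): an extrapolation theorem. {\it J. Math. Soc. Japan} {\bf 3} (1951), 296--305.
\end{thebibliography}

\end{document}
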